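# Unitary Friedberg–Jacquet periods and central L-values, without local hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be any quadratic extension of number fields, and let $\Pi$ be a discrete generic parameter for $\mathrm U(2n)$ that is the base change of a representation of symplectic type. We prove that if $L(\tfrac12,\Pi)\neq0$, then some cuspidal representation with base change $\Pi$ has a nonzero $\mathrm U(n)\times\mathrm U(n)$-period. This is the open direction of a conjecture of Xiao–Zhang and Leslie–Xiao–Zhang. There are no local hypotheses, and $\Pi$ may be endoscopic. We prove corresponding results for unitary Shalika periods and $\mathrm{GL}_n(E)$-periods. The main new ingredient is a fundamental lemma, for the full Hecke algebra of $\mathrm{GL}_{2n}(E)$, comparing Shalika–Whittaker orbital integrals on $\mathrm U(n,n)$ and $\mathrm{GL}_{2n}$.

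## 1. Introduction

Let $E/F$ be a quadratic extension of number fields, with quadratic character $\eta$, and let $\mathbb A=\mathbb A_F$. Write $[H]=H(F)\backslash H(\mathbb A)$. For Hermitian spaces $W_1,W_2$ of dimension $n$, the *unitary Friedberg–Jacquet period* of a cusp form on $\mathrm U(W_1\oplus W_2)$ is its integral over $[\mathrm U(W_1)\times \mathrm U(W_2)]$.

Leslie [L1] introduced relative endoscopy in order to relate these periods to central $L$-values. The expected relation, in line with Getz–Wambach [GW], is the following case of [LXZ1, Conjecture 1.1]; see also [L2, Conjecture 1.1]. A unitary cuspidal representation is of *symplectic type* if its exterior square $L$-function has a pole at $1$.

**Conjecture.** Let $\pi_0$ be a cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A)$ of symplectic type whose base change $\Pi$ is cuspidal. Then $L(\frac12,\Pi)\ne0$ if and only if, for some $W_1,W_2$, a cuspidal representation of $\mathrm U(W_1\oplus W_2)$ with weak base change $\Pi$ has a nonzero period.

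### Previous results

That a nonzero period forces a nonzero central value is due to Chen–Gan [CG] and, under a local hypothesis, to Pollack–Wan–Zydor [PWZ].

For the existence of a nonzero period in arbitrary rank, the best previous result is that of Leslie–Xiao–Zhang [LXZ2, Theorem 1.1]. They take $\pi_0$ cuspidal and assume all of the following.

- $E/F$ is everywhere unramified, and split at the places of small residue characteristic.
- $\pi_0$ is unramified at every nonsplit finite place.
- $\pi_0$ is supercuspidal at one split place and relatively elliptic at another.
- At nonsplit real places, $\pi_0$ comes from a distinguished representation of the compact unitary group.

They treat $\mathrm{GL}_n(E)$-periods under the further assumption that all archimedean places split. Fundamental lemmas toward stabilizing the trace formulas of this approach are proved in [L2] and [HL].

### New results

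Fix an isobaric sum $\pi_0=\pi_1\boxplus\dots\boxplus\pi_r$ on $\mathrm{GL}_{2n}(\mathbb A)$, with each $\pi_i$ cuspidal of symplectic type. Assume that its base change $\Pi=\boxplus_j\Pi_j$ is a sum of pairwise non-isomorphic conjugate self-dual cuspidal representations. This is automatic if $\Pi$ is cuspidal.

**Theorem A.** *If $L(\frac12,\Pi)\neq0$, there are Hermitian spaces $W_1,W_2$ of dimension $n$ and a cuspidal representation of $\mathrm U(W_1\oplus W_2)(\mathbb A)$, with weak base change $\Pi$, whose $\mathrm U(W_1)\times\mathrm U(W_2)$-period is nonzero.*

This proves the open direction of the conjecture and extends it to endoscopic parameters. It follows from the next theorem, whose notation is defined in §2.

**Theorem B.**

1. *There are a generic cuspidal representation $\sigma$ of the quasi-split group $\mathrm U(n,n)$ with base change $\Pi$, and an invertible Hermitian matrix $B$, such that the unitary Shalika period $\mathrm{Sh}_B$ is nonzero on $\sigma$.*
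2. *Suppose that for each $i$ at least one of $L(\frac12,\pi_i)$ and $L(\frac12,\pi_i\otimes\eta)$ is nonzero. Then some generic cuspidal representation of $\mathrm U(n,n)$ with base change $\Pi$ has a nonzero period over the Siegel Levi subgroup $\mathrm{Res}_{E/F}\mathrm{GL}_n$.*

For $n=2$, compare part 1 with Furusawa–Morimoto [FM]. Part 2 is the existence direction of the "inert–inert" case of [LXZ1, Conjecture 1.1]. We do not prove the converse of part 2, and we do not treat the general biquadratic case of that conjecture.

### Method

We compare the Shalika–Whittaker relative trace formulas of $\mathrm U(n,n)$ and $\mathrm{GL}_{2n}$. Their regular stabilizers are trivial, so we need neither a stabilization nor the smooth transfer conjecture of [L1]. The linear formula goes back to Friedberg–Jacquet [FJ2]. A different fundamental lemma, comparing it with the Kuznetsov formula of $\mathrm{SO}_{2n+1}$, was recently proved by Mao–Wan [MaW].

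Our fundamental lemma is Theorem 4.1. Its proof combines Jacquet's inversion formula and uncertainty principle for Kloosterman integrals [J1, J2] with the involution that exchanges two transversal Lagrangians.

In §6 we isolate $\Pi$ using only Hecke operators at finite places. This replaces the archimedean multipliers of [BLZZ] by Rankin–Selberg averaging, an idea familiar from Langlands' "beyond endoscopy" (cf. [V]). The passage from Theorem B to Theorem A is the theta correspondence argument of [CG].

## 2. Notation

In this section $E$ is any quadratic étale algebra over a local or global field $F$ of characteristic zero. Fix a nontrivial additive character $\psi$ of $F$ or of $\mathbb A/F$. Put $a^*={}^t\bar a$. Let $\mathrm{Her}_n$ be the space of Hermitian matrices and $\mathrm{Her}_n^\circ$ its invertible locus. Set
$$w=\begin{pmatrix}0&-1_n\\1_n&0\end{pmatrix},\qquad G=\{g\in\mathrm{GL}_{2n}(E):gwg^*=w\},$$
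$$m(a)=\begin{pmatrix}a&\\&a^{*-1}\end{pmatrix},\qquad n(T)=\begin{pmatrix}1&T\\&1\end{pmatrix},\qquad \nu(a)=|\mathrm{Nm}\det a|_F.$$
Let $M=m(\mathrm{GL}_n(E))$ and $P=M\,n(\mathrm{Her}_n)$. Let $N_0\subset \mathrm{GL}_n(E)$ be the upper unitriangular group, and put $N=m(N_0)\,n(\mathrm{Her}_n)$. For $t\in\{0,1\}$ define
$$\theta_t(n(T)m(u))=\psi\Big(tT_{nn}+t\sum_i\mathrm{Tr}\,u_{i,i+1}\Big).$$
We also regard $\theta_t$ as a character of $N_0$. The character $\theta=\theta_1$ of the maximal unipotent subgroup $N$ is generic. Elements of $(F^\times)^n$ are viewed as diagonal matrices.

Objects attached to the split algebra $F\times F$ carry a prime. The first projection identifies $G'$ with $\mathrm{GL}_{2n}$ and $\mathrm{Her}'_n$ with the space of all $n\times n$ matrices.

In the global case, for $B\in\mathrm{Her}_n^\circ(F)$, put $\mathrm U(B)=\{a:a^*Ba=B\}$ and
$$\mathrm{Sh}_B(\varphi)=\int_{[\mathrm U(B)]}\int_{[\mathrm{Her}_n]}\varphi(n(T)m(a))\,\psi(-\mathrm{tr}\,BT)\,dT\,da .$$
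For $G'$, all automorphic quotients are taken modulo the centre of $G'(\mathbb A)$. Then $\mathrm{Sh}_1$ is the usual Shalika period.

## 3. Kloosterman integrals

In §§3–4, $F$ is non-archimedean, with integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q>2$. The algebra $E$ is unramified or split, and $\psi$ has conductor $\mathcal O$. Integral points have volume one. Write $[x]=\eta(x)|x|$, and $|\lambda|=\sum\lambda_i$ for $\lambda\in\mathbb Z^n$.

The two lemmas of this section are versions of results of Jacquet [J1, J2]. We prove them in the form needed.

**Definition.** A *$t$-chain* is a sequence of functions
$$\Omega_j(c_1,\dots,c_j,b_{j+1},\dots,b_n),\qquad 0\le j\le n,$$
on $(F^\times)^n$ with the following property. For $j\geq1$, with the other variables fixed, $c_j\mapsto\Omega_j$ extends to an element of $C_c^\infty(F)$, and
$$\int_F\Omega_j\,\psi(-b_jc_j)\,dc_j=\psi\Big(\frac{-t}{c_{j-1}b_j}\Big)\,\Omega_{j-1}.\tag{3.1}$$
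The factor on the right is omitted when $j=1$.

This definition does not involve $E$. A chain is determined by either of its two ends.

For $\Phi\in C_c^\infty(\mathrm{Her}_n)$ put $\widehat\Phi(B)=\int\Phi(C)\psi(-\mathrm{tr}\,BC)\,dC$ and
$$\Omega^t(\Phi;c)=\prod_i[c_i]^{n-i}\int_{N_0}\Phi(u^*cu)\,\theta_t(u)^{-1}du,$$
$$\check\Omega^t(\Phi;b)=\prod_i[b_i]^{i-1}\int_{N_0}\Phi(u^{-1}bu^{*-1})\,\theta_t(u)^{-1}du .$$

**Lemma 3.1.** *There is a $t$-chain with $\Omega_n=\Omega^t(\Phi;\cdot)$ and $\Omega_0=\check\Omega^t(\widehat\Phi;\cdot)$.*

*Proof.* We use induction on $n$; the case $n=1$ is trivial. Write $(C,x,z)$ for $\left(\begin{smallmatrix}C&x\\x^*&z\end{smallmatrix}\right)$, with $C\in\mathrm{Her}_{n-1}$. Let $\Phi^\natural(C,y,b)$ be the Fourier transform of $\Phi$ in $(x,z)$. For $b\ne0$ define $\Phi_b\in C_c^\infty(\mathrm{Her}_{n-1})$ by
$$\Phi_b(C)=[b]^{n-1}\int_{E^{n-1}}\Phi^\natural(C,-bv,b)\,\psi(-b\,v^*Cv-t\,\mathrm{Tr}\,v_{n-1})\,dv .$$
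Then
$$\widehat{\Phi_b}(B)=[b]^{n-1}\int\widehat\Phi(B+bvv^*,-bv,b)\,\psi(-t\,\mathrm{Tr}\,v_{n-1})\,dv.$$
Therefore $\check\Omega^t(\widehat\Phi;b_1,\dots,b_{n-1},b)=\check\Omega^t(\widehat{\Phi_b};b_1,\dots,b_{n-1})$.

For invertible Hermitian $A$, Weil's formula is the identity of distributions
$$\int\psi(v^*Av+\mathrm{Tr}\,\xi^*v)\,dv=[\det A]^{-1}\psi(-\xi^*A^{-1}\xi).$$
Let $C$ be invertible. Apply the formula with $A=bC$ and $\xi=Cy-te_{n-1}$, and then substitute $y=-bv$. This gives
$$\begin{aligned}
&[\det C]\iint\Phi(C,Cv,c_n+v^*Cv)\,\psi(-bc_n-t\,\mathrm{Tr}\,v_{n-1})\,dv\,dc_n\\
&\quad=[\det C]\iint\Phi^\natural(C,y,b)\,\psi\big(b\,v^*Cv+\mathrm{Tr}(Cy-te_{n-1})^*v\big)\,dy\,dv\\
&\quad=\psi\big(-t\,(C^{-1})_{n-1,n-1}/b\big)\,\Phi_b(C).
\end{aligned}$$
Take $C=u^*\mathrm{diag}(c_1,\dots,c_{n-1})u$ with $u$ upper unitriangular, so that $(C^{-1})_{n-1,n-1}=1/c_{n-1}$. Integrating against $\theta_t(u)^{-1}$ gives (3.1) for $j=n$, with $\Omega_{n-1}=\Omega^t(\Phi_{b_n};c_1,\dots,c_{n-1})$.

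For fixed $c_1,\dots,c_{n-1}$, the function $(u,c_n)\mapsto\Phi(u^*cu)$ has compact support in $N_0\times F$. This gives the required regularity in $c_n$. Now apply the induction hypothesis to $\Phi_{b_n}$. ∎

**Lemma 3.2.** *Let $(\Omega_j)$ be a nonzero $1$-chain. Suppose that the valuation vectors of the points where $\Omega_n\neq0$ have a lexicographically least element $\lambda$. Suppose that $\Omega_0$ is supported on $\mathrm{val}(b_1\cdots b_n)\ge-k$. Then $|\lambda|\le k$. If $|\lambda|=k$, then $\lambda_1\le\dots\le\lambda_n$, and $\Omega_n$ is constant on $\varpi^\lambda(\mathcal O^\times)^n$.*

*Proof.* We prove by induction on $j$ that if $\mathrm{val}\,c_i=\lambda_i$ for all $i\le j$ and $\Omega_j\ne0$, then
$$\mathrm{val}(b_{j+1}\cdots b_n)\ge\lambda_1+\dots+\lambda_j-k.$$
For $j=0$ this is the hypothesis.

Fix $c_i$ of valuation $\lambda_i$ for $i<j$, and fix $b_{j+1},\dots,b_n$. The function $\Omega_j(c_1,\dots,c_j,\cdot)$ is determined linearly by $\Omega_n(c_1,\dots,c_j,\cdot)$. So by minimality of $\lambda$, the function $c_j\mapsto\Omega_j$ is supported in $\varpi^{\lambda_j}\mathcal O$. By (3.1) and the induction hypothesis, it is invariant under translation by $\varpi^e\mathcal O$, where
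$$e=k+\mathrm{val}(b_{j+1}\cdots b_n)-\lambda_1-\dots-\lambda_{j-1}.$$
It therefore vanishes unless $e\ge\lambda_j$, which is the assertion. When $e=\lambda_j$ it is a multiple of $\mathbf 1_{\varpi^{\lambda_j}\mathcal O}$. The case $j=n$ gives $|\lambda|\le k$.

Now suppose $|\lambda|=k$. Let $\omega_j$ be the restriction of $\Omega_j$ to the set where $\mathrm{val}\,c_i=\lambda_i$ and $\mathrm{val}\,b_i=-\lambda_i$. On this set $e=\lambda_j$. Hence $\omega_j$ is independent of $c_j$, and for $j\ge2$
$$\omega_{j-1}=q^{-\lambda_j}\,\psi(1/(c_{j-1}b_j))\,\omega_j .$$
Since $\omega_n\ne0$, all the $\omega_j$ are nonzero. The left side is independent of $c_{j-1}$, and $\omega_j$ does not involve $b_j$. So on this set $\psi(1/(c_{j-1}b_j))$ is a function of $c_{j-1}$ times a function of $b_j$. Thus
$$\psi\big(\varpi^{\lambda_j-\lambda_{j-1}}(x-1)(y-1)\big)=1\qquad\text{for all }x,y\in\mathcal O^\times.$$
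As $q>2$, this forces $\lambda_{j-1}\le\lambda_j$. The exponential factors are then all $1$, so the $\omega_j$ are proportional. Hence $\omega_n$ is independent of every $c_j$. ∎

## 4. The fundamental lemma

### 4.1 Statement

Put $K=G(\mathcal O)$ and $\ell(a)=\mathrm{val}\,\mathrm{Nm}\det a$. Let $\mathcal C$ be the space of locally constant functions $f$ on $G\times\mathbb Z$ that satisfy
$$f(m(a)g,k+\ell(a))=f(g,k)$$
and have compact support modulo this action of $M$. The group $G$ acts by right translation $R$. The *basic function* $f_0$ is the characteristic function of $\{(m(a)\kappa,\ell(a)):a\in\mathrm{GL}_n(E),\ \kappa\in K\}$.

Define
$$\phi_f(B,g,k)=\int_{\mathrm{Her}_n}f(n(C)g,k)\,\psi(-\mathrm{tr}\,BC)\,dC .$$
By the Iwasawa decomposition, $f\mapsto\phi_f$ is a bijection onto the space of functions satisfying
$$\phi(B,n(T)m(a)g,k+\ell(a))=\psi(\mathrm{tr}\,BT)\,\nu(a)^n\,\phi(a^*Ba,g,k)\tag{4.1}$$
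whose restriction to $\mathrm{Her}_n\times K\times\mathbb Z$ is locally constant and compactly supported.

The quantity $k+\mathrm{val}\det B$ takes the same value at the two arguments in (4.1). Hence it is bounded below on the support of $\phi_f$. Also, multiplying $\phi_f$ by the characteristic function of $\{k+\mathrm{val}\det B=d\}$ defines an operator $p_d$ on $\mathcal C$.

On $\mathrm{Her}_n\times K\times\mathbb Z$, the function $\phi_{f_0}$ is the characteristic function of $\{B\text{ integral},\ k=0\}$. Thus
$$k+\mathrm{val}\det B\ge0\quad\text{on the support of }\phi_{f_0}.\tag{4.2}$$

Comparing bottom rows shows that
$$wn(T)\in n(\mathrm{Her}_n)\,m(a)K\ \Longrightarrow\ a\text{ and }a^*T\text{ are integral}.\tag{4.3}$$
In that situation $\ell(a)\ge0$, with equality only for integral $T$, and an upper bound on $\ell(a)$ bounds $T$. Therefore
$$\Phi^t_{f,k}(C)=\int_{\mathrm{Her}_n}f(n(C)\,w\,n(T),k)\,\psi(-tT_{nn})\,dT$$
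lies in $C_c^\infty(\mathrm{Her}_n)$. Define $\Omega^t_f(c,k)=\Omega^t(\Phi^t_{f,k};c)$ and
$$\check\Omega^t_f(b,k)=\check\Omega^t(\widehat{\Phi^t_{f,k}};b)=\prod_i[b_i]^{i-1}\int_N\phi_f(b,wu,k)\,\theta_t(u)^{-1}du.\tag{4.4}$$

We say that $f\in\mathcal C$ and $f'\in\mathcal C'$ *match* if $\Omega^1_f=\Omega^1_{f'}$. By Lemma 3.1, this is equivalent to $\check\Omega^1_f=\check\Omega^1_{f'}$.

The spherical Hecke algebra $\mathcal H$ of $\mathrm{GL}_{2n}(E)$ maps to those of $G$ and $G'$ by standard base change. It therefore acts on $\mathcal C^K$ and $\mathcal C'^{K'}$.

**Theorem 4.1.** *For every $h\in\mathcal H$, the functions $R(h)f_0$ and $R(h)f_0'$ match.*

### 4.2 The unit element

Define an involution of $\mathcal C$ by $(\iota f)(g,k)=f(wg,-k)$. It fixes $f_0$. For invertible $C$, matrix multiplication gives
$$w\,n(C)\,w=m(C^{-1})\,n(-C)\,w\,n(-C^{-1}).$$
If $C=u^*cu$ then $(C^{-1})_{nn}=1/c_n$. Since $\eta(-1)=1$, we obtain
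$$\Omega^t_{\iota f}(c,k)=\psi(-t/c_n)\;\Omega^t_f(-c,\,2\,\mathrm{val}\det c-k).\tag{4.5}$$

Let $D=\Omega^1_{f_0}-\Omega^1_{f_0'}$. If $n(C)wn(T)\in m(a)K$, then $a$ and $a^{-1}C$ are integral. So $D$ is supported where $k\ge0$ and $c_1\cdots c_i\in\mathcal O$ for all $i$. By (4.5),
$$D(c,k)=\psi(-1/c_n)\,D(-c,\,2\,\mathrm{val}\det c-k).\tag{4.6}$$

Suppose $D\ne0$. Let $k$ be least with $D(\cdot,k)\ne0$, and let $\lambda$ be the lexicographically least valuation vector in the support of $D(\cdot,k)$. By (4.6) and the minimality of $k$, we have $|\lambda|\ge k$.

By Lemma 3.1 and (4.2), Lemma 3.2 applies to $D(\cdot,k)$. Hence $|\lambda|=k$ and $\lambda_1\le\dots\le\lambda_n$. Moreover $D(\cdot,k)$ is a nonzero constant on $\varpi^\lambda(\mathcal O^\times)^n$.

Now (4.6) gives $\psi(1/c_n)=1$ for all $c_n$ of valuation $\lambda_n$, so $\lambda_n\le0$. Since $\lambda_1\ge0$, we get $\lambda=0$ and $k=0$.

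But $\Phi^1_{f_0,0}=\mathbf 1_{\mathrm{Her}_n(\mathcal O)}$ by (4.3), and for $u\in N_0$ the matrix $u^*u$ is integral exactly when $u$ is. So $D(1,0)=1-1=0$, a contradiction. Thus $f_0$ and $f_0'$ match.

### 4.3 The Hecke algebra

Put $(\mathsf sf)(g,k)=f(g,k+1)$. The operators $\mathsf s$, $p_d$ and $\iota$ commute with $G$. By (4.4) and (4.5) they preserve matching. We shall express the Hecke action in terms of them.

For $f\in\mathcal C^K$, the functions $\Omega_f^0$ and $\check\Omega_f^0$ depend only on valuations, because every unit is the norm of a unit. Form the two-sided formal series in $z=(z_1,\dots,z_n)$ and $Y$
$$\mathsf A_f=\sum_{\lambda,k}q^{-|\lambda|/2}\,\Omega^0_f(\varpi^\lambda,k)\,z^{-\lambda}Y^{k-|\lambda|},\qquad
\mathsf B_f=\sum_{\mu,k}q^{-|\mu|/2}\,\check\Omega^0_f(\varpi^\mu,k)\,z^{\mu}Y^{k+|\mu|}.$$
The powers of $Y$ in $\mathsf B_f$ are bounded below. The series $\mathsf B_{p_df}$ is the part of $\mathsf B_f$ of degree $d$ in $Y$, and $\mathsf B_{\mathsf sf}=Y^{-1}\mathsf B_f$.

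**Step 1: $f\mapsto\mathsf B_f$ is injective on $p_0\mathcal C^K$.**

Let $f\ne0$, and let $k$ be least with $\Psi=\phi_f(\cdot,1,k)\ne0$. By (4.3), $\widehat{\Phi^0_{f,k}}=\Psi$. The function $\Psi$ has compact support in $\mathrm{Her}_n^\circ$ and is invariant under $\mathrm{GL}_n(\mathcal O_E)$. The orbits of this group are represented by the matrices $\varpi^\mu$ with $\mu_1\ge\dots\ge\mu_n$.

Choose such a $\mu$ in the support of $\Psi$ with $(\mu_n,\dots,\mu_1)$ lexicographically least. For $u\in N_0$, the matrix $u^{-1}\varpi^\mu u^{*-1}$ has the same lower right principal minors as $\varpi^\mu$. So its elementary divisors are lexicographically at most those of $\varpi^\mu$. If it lies in the support of $\Psi$, it therefore lies in the orbit of $\varpi^\mu$. Thus $\check\Omega^0_f(\varpi^\mu,k)$ is a nonzero multiple of $\Psi(\varpi^\mu)$.

**Step 2: the action of $\mathcal H$.**

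Let $\delta$ be the modulus character of the Borel subgroup. For diagonal $a$ we have $\delta(m(a))=\prod_i|\mathrm{Nm}\,a_i|^{2n+1-2i}$. By (4.1),
$$\delta(m(a))^{-1/2}\int_N\phi_f(b,wu\,m(a),k)\,du=\prod_i|\mathrm{Nm}\,a_i|^{\frac12-i}\int_N\phi_f(a^{-1}ba^{*-1},wu,k+\ell(a))\,du .$$
By the definition of the Satake transform, it follows that
$$\mathsf B_{R(h)f}=\widehat h(z)\,\mathsf B_f .$$
Here $\widehat h(z)$ is the eigenvalue of $h$ on the principal series induced from $m(a)\mapsto\prod_iz_i^{\mathrm{val}\,\mathrm{Nm}\,a_i}$.

These principal series of $G$ and of $G'$ have the same base change to $\mathrm{GL}_{2n}(E)$. Its parameter is $(z_i^{\pm2})$ if $E$ is a field, and two copies of $(z_i^{\pm1})$ if $E$ is split. So $\widehat h(z)$ is the same for both groups. It lies in the ring $\mathcal R$ of Laurent polynomials invariant under permutations and inversions of the $z_i$.

**Step 3: the action of $\iota$.**

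For an $\mathcal O^\times$-invariant function $\xi\in C_c^\infty(F)$,
$$(1-q^{-1/2}x)\sum_jq^{-j/2}\xi(\varpi^j)x^j=(1-q^{-1/2}x^{-1})\sum_jq^{-j/2}\widehat\xi(\varpi^j)x^{-j}.$$
It suffices to check this for $\xi=\mathbf 1_{\varpi^e\mathcal O}$, where both sides equal $q^{-e/2}x^e$. Applying it at each step of a $0$-chain gives
$$\prod_i(1-q^{-1/2}z_i^{-1}Y^{-1})\,\mathsf A_f=\prod_i(1-q^{-1/2}z_iY)\,\mathsf B_f .$$

Put $\Delta(Y)=\prod_i(1-q^{-1/2}z_iY)(1-q^{-1/2}z_i^{-1}Y)$. Then $\Delta(Y)\mathsf B_f$ is $\mathsf A_f$ times a fixed Laurent polynomial that is invariant under $Y\mapsto Y^{-1}$. By (4.5), $\mathsf A_{\iota f}(Y)=\mathsf A_f(Y^{-1})$. Therefore
$$\Delta(Y)\,\mathsf B_{\iota f}(Y)=\Delta(Y^{-1})\,\mathsf B_f(Y^{-1}).$$

Expand $\Delta(Y^{-1})/\Delta(Y)=\sum_{d\ge-2n}\gamma_d(z)Y^d$. The operator $\mathsf T_d=\mathsf s^dp_d\,\iota$ preserves $p_0\mathcal C^K$. On that space $\mathsf B_f$ does not involve $Y$, so $\mathsf B_{\mathsf T_df}=\gamma_d\,\mathsf B_f$.

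**Step 4: conclusion.**

The $\gamma_d$ generate $\mathcal R$, because power sums generate $\mathcal R$ and
$$\log\frac{q^nY^{2n}\Delta(Y^{-1})}{\Delta(Y)}=\sum_{j\ge1}\frac{q^{-j/2}-q^{j/2}}{j}\sum_i(z_i^j+z_i^{-j})\,Y^j.$$
Write $\widehat h$ as a polynomial in the $\gamma_d$. By Steps 1–3, $R(h)$ is given by the same polynomial in the $\mathsf T_d$ on both $p_0\mathcal C^K$ and $p_0\mathcal C'^{K'}$. So $R(h)$ preserves matching on these spaces.

Apply this to the matching pair $\mathsf s^dp_df_0$ and $\mathsf s^dp_df_0'$. We find that $p_dR(h)f_0$ and $p_dR(h)f_0'$ match for every $d$. By (4.4), this proves Theorem 4.1. ∎

## 5. The global comparison

We return to the number fields of §1. Let $S$ be a finite set of places containing the archimedean and dyadic places and those where $E$, $\psi$ or $\pi_0$ ramifies. Let $\mathbb T$ be the spherical Hecke algebra of $\mathrm{GL}_{2n}(\mathbb A_E^S)$.

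**Test functions.** For $v\in S$, a *test function* is a smooth function $\phi_v$ on $\mathrm{Her}_n^\circ(F_v)\times G(F_v)$ that satisfies (4.1), without the variable $k$, and has compact support modulo $P(F_v)$. Here $p=n(T)m(a)$ sends $(B,g)$ to $(a^{*-1}Ba^{-1},pg)$.

The $P$-translates of the pairs $(b,wu)$, with $b\in\mathbb G_m^n$ and $u\in N$, form a Zariski open set isomorphic to $P\times\mathbb G_m^n\times N$. Call $\phi_v$ *regular* if its support lies in this set. Put
$$O(\phi_v,b)=\int_{N(F_v)}\phi_v(b,wu)\,\theta(u)^{-1}du .$$
As $\phi_v$ runs over the regular test functions, $O(\phi_v,\cdot)$ runs over all of $C_c^\infty((F_v^\times)^n)$.

Put $\epsilon_v(b)=\prod_i\eta_v(b_i)^{i-1}$. We say that $\phi_S=\otimes\phi_v$ and $\phi'_S=\otimes\phi_v'$ *match* if the following hold.

- At complex places, where $G=G'$, we have $\phi_v=\phi_v'$.
- At every other $v\in S$, both functions are regular and $O(\phi_v,b)=\epsilon_v(b)\,O(\phi'_v,b)$.

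Any $\phi'_S$ that is regular at the non-complex places has a matching $\phi_S$.

**Poincaré series.** Let $s\in\mathbb C$. For $v\in S$ put
$$\phi_{v,s}=|\det B|^{-s}\phi_v,\qquad f_{v,s}(g)=\int\phi_{v,s}(B,g)\,dB,$$
using the self-dual measure. For $v\notin S$ put
$$f_{v,s}=\sum_kq_v^{-ks}f_0(\cdot,k),\qquad \phi_{v,s}=\sum_kq_v^{-ks}\phi_{f_0}(\cdot,\cdot,k).$$
Let $f_s$ and $\phi_s$ be the products over all places. Then $f_s(m(a)g)=\nu(a)^sf_s(g)$. Define
$$\Theta_s(g)=\sum_{\gamma\in M(F)\backslash G(F)}f_s(\gamma g)=\sum_{\gamma\in P(F)\backslash G(F)}\ \sum_{B\in\mathrm{Her}^\circ_n(F)}\phi_s(B,\gamma g).\tag{5.1}$$
The second equality is Poisson summation on $\mathrm{Her}_n$.

The first series sums a Schwartz section over the rational points of the affine variety $M\backslash G$. It therefore converges for all $s$. It is entire in $s$, and it has uniform moderate growth, locally uniformly in $s$.

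For $\mathrm{Re}\,s\gg0$ the double sum also converges absolutely, with moderate growth. To see this, write $\gamma g=n(T)m(a)\kappa$, where we may take $a$ in a Siegel set. Let $t_1\gg\dots\gg t_n$ be the absolute values of its diagonal entries; for $G'$, treat the two components of $a$ separately. Below, $C$ denotes varying constants.

The number $t_1^{-1}$ is comparable to the height of $xg$ for a nonzero rational vector $x$. So $t_i\ll\|g\|^{C}$ for all $i$, and hence $\|a\|\ll\|g\|^C\nu(a)^{-C}$. Counting lattice points gives
$$\sum_B|\phi_s(B,\gamma g)|\ll\|g\|^{C}\,\nu(a)^{\mathrm{Re}\,s-C}.$$
The sum over $\gamma$ is then bounded by a convergent Siegel Eisenstein series.

Define $\Theta'_s$ on $[G']$ in the same way. Let $\mathcal W(\Theta)=\int_{[N]}\Theta(u)\theta(u)^{-1}du$, using the product of the local measures.

**Proposition 5.1.** *If $\phi_S$ and $\phi_S'$ match, then $\mathcal W(R(h)\Theta_s)=\mathcal W(R(h)\Theta'_s)$ for all $h\in\mathbb T$ and $s\in\mathbb C$.*

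*Proof.* Both sides are entire, so we may take $\mathrm{Re}\,s\gg0$. We may also assume that $h$ is factorizable. Only pairs $(B,\gamma)$ in the regular open set contribute to the integral of (5.1) over $[N]$. Unfolding gives
$$\mathcal W(R(h)\Theta_s)=\sum_{b\in(F^\times)^n}\prod_vO(R(h_v)\phi_{v,s},b),$$
where $R(h_v)$ is the identity for $v\in S$. The same formula holds for $G'$. The factors at $v$ on the two sides differ by $\epsilon_v(b)$. This holds by definition for $v\in S$, and by Theorem 4.1 and (4.4) for $v\notin S$. Finally $\prod_v\epsilon_v(b)=1$. ∎

## 6. Isolating $\Pi$

We use the following known results.

**(a)** The decomposition of $L^2$ according to cuspidal data induces continuous projections $\Theta\mapsto\Theta_{\mathfrak X}$, for any set $\mathfrak X$ of cuspidal data. They act on Schwartz functions and, by duality, on functions of uniform moderate growth [BCZ, §2.9].

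**(b)** A generic cuspidal representation of a quasi-split group $\mathrm U(m,m)$ has an isobaric base change, compatible at the unramified places [KK]. The same holds for $\mathrm{GL}_m$, where two cuspidal representations whose base changes share a constituent are equal or differ by $\eta$ [AC].

**(c)** For generic cuspidal $\tau$ on these groups, $L^S(z,\mathrm{BC}(\tau)\times\widetilde\Pi_j)$ has a functional equation with factor $\prod_{v\in S}\gamma_v(z)$. The $\gamma_v$ are multiplicative under parabolic induction, and they are Artin factors at archimedean places [Sh1].

For $G$, let $\mathfrak X$ consist of the cuspidal data $(G,\sigma)$ with $\sigma$ generic of base change $\Pi$. For $G'$, let $\mathfrak X$ consist of the cuspidal data of the members of the finite set
$$\mathfrak P=\{\boxplus_i(\pi_i\otimes\eta^{e_i}):e_i\in\{0,1\}\}.$$
Each member of $\mathfrak P$ is a sum of pairwise distinct cuspidal representations of symplectic type. Write $\widehat h(\Pi)$ for the eigenvalue of $h\in\mathbb T$ on $\Pi$.

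**Proposition 6.1.** *There are $h_X\in\mathbb T$, for $X\ge2$, such that as $X\to\infty$ we have $\widehat h_X(\Pi)\to1$ and*
$$\mathcal W\big(R(h_X)(\Theta-\Theta_{\mathfrak X})\big)\longrightarrow0$$
*for every $K^S$-invariant $\Theta$ of uniform moderate growth on $[G]$ or $[G']$.*

*Proof.* **Construction.** Use the Satake isomorphism to define $h_{j,\mathfrak a}\in\mathbb T$, for ideals $\mathfrak a$ of $\mathcal O_E$ prime to $S$, by the formal identity
$$\sum_{\mathfrak a}\widehat h_{j,\mathfrak a}(\Sigma)\,(\mathrm N\mathfrak a)^{-z}=L^S(z,\Sigma\times\widetilde\Pi_j)$$
for all unramified $\Sigma$. Fix a nonzero nonnegative $\rho\in C_c^\infty(\mathbb R_{>0})$, and set
$$h_X=\prod_jh_{j,X},\qquad h_{j,X}=\frac{\kappa_j}{X}\sum_{\mathfrak a}\rho(\mathrm N\mathfrak a/X)\,h_{j,\mathfrak a}.$$

The $\Pi_j$ are distinct and conjugate self-dual, so no two differ by a twist $|\det|^\lambda$. By Rankin–Selberg theory, including nonvanishing on $\mathrm{Re}\,z=1$, the only pole of $L^S(z,\Pi\times\widetilde\Pi_j)$ is a simple pole at $1$. By Mellin inversion we can choose the constants $\kappa_j$ so that $\widehat h_{j,X}(\Pi)\to1$.

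The eigenvalues of $h_{j,X}$ on unitary representations of either group are $O(X^C)$. By triangularity of the Satake transform, the image of $h_X$ on either group is supported on $\|g\|\ll X^C$. The Plancherel formula and Cauchy–Schwarz then bound its $L^1$-norm by a power of $X$.

**Reduction to an $L^2$ estimate.** By the Dixmier–Malliavin theorem we may assume $\Theta=R(\alpha)\Theta^0$. Here $\alpha\in C_c^\infty(G(F_S))$, and $\Theta^0$ is $K^S$-invariant of uniform moderate growth. There is a $K^S$-invariant Whittaker Poincaré series $\mathcal P\in C_c^\infty([G])$ such that $\mathcal W(R(\alpha)\Xi)=\langle\Xi,\mathcal P\rangle$ for all $K^S$-invariant $\Xi$. The same applies to $G'$.

By (a), $\mathcal Q=\mathcal P-\mathcal P_{\mathfrak X}$ is a Schwartz function. We must show that $\langle\Theta^0,R(h_X)^*\mathcal Q\rangle\to0$. We claim that
$$\|R(h_X)^*\mathcal Q\|_{L^2}\ll_AX^{-A}\qquad\text{for every }A.\tag{6.1}$$
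For each $e$, the $L^2$-norm of $\|g\|^{2e}R(h_X)^*\mathcal Q$ is bounded by a fixed power of $X$. Given (6.1), Cauchy–Schwarz shows that the $L^2$-norm of $\|g\|^{e}R(h_X)^*\mathcal Q$ tends to $0$. This suffices, since $\Theta^0$ has moderate growth.

**Proof of (6.1).** Pseudo-Eisenstein series built from nongeneric cusp forms have zero Whittaker coefficient. So only generic cuspidal data $(L,\tau)\notin\mathfrak X$ occur in $\mathcal Q$. By Langlands' spectral decomposition, the representations $\varsigma$ occurring in $\mathcal Q$ are subquotients of $\mathrm{Ind}\,\tau_\lambda$ for such data, with $\tau$ unitary and $\mathrm{Re}\,\lambda$ in a fixed bounded set. Let $\Sigma$ be the isobaric representation of $\mathrm{GL}_{2n}(\mathbb A_E)$ attached to $\tau_\lambda$ by (b).

Some $\Pi_j$ is not a twist of any constituent of $\Sigma$. Otherwise, by counting degrees, the constituents would be twists of the $\Pi_j$, each occurring once. For $G'$ this puts $(L,\tau)$ in $\mathfrak X$, by (b). For $G$, a general linear factor of $L$ would contribute both a constituent and its conjugate dual, and these would be twists of the same $\Pi_j$. So $L=G$, and conjugate self-duality gives $\Sigma=\Pi$. Again $(L,\tau)\in\mathfrak X$, a contradiction.

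For such a $j$, the function $L^S(z,\Sigma\times\widetilde\Pi_j)$ is entire, with polynomial growth in vertical strips. Shift the Mellin integral for $\widehat h_{j,X}(\varsigma)$ to $\mathrm{Re}\,z=-A$, with $A$ large, and apply (c). On that line:

- The dual Euler product is bounded, uniformly in $\varsigma$.
- At finite $v\in S$, the factor $\gamma_v$ is uniformly bounded. Indeed $\varsigma_v$ is unitary of bounded level, so its supercuspidal support stays in a compact subset of the Bernstein variety, and $\gamma_v$ is multiplicative.
- By Stirling's formula, the archimedean factors are $O((1+|z|+\|\varsigma\|)^{C_A})$. Here $\|\varsigma\|$ is the norm of the infinitesimal character.

Bounding the other factors of $h_X$ trivially, we get
$$\widehat h_X(\varsigma)\ll_AX^{C-A}(1+\|\varsigma\|)^{C_A},$$
with $C$ independent of $A$. Any power of $1+\|\varsigma\|$ is dominated by the sum of the absolute eigenvalues of finitely many elements of the centre $\mathfrak z$ of the enveloping algebra. Since $\mathfrak z\mathcal Q\subset L^2$, (6.1) follows. ∎

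The algebra $\mathbb T$ acts on $\Theta_{s,\mathfrak X}$ through the eigenvalues of $\Pi$. Propositions 5.1 and 6.1 therefore give, for matching test functions,
$$\mathcal W(\Theta_{s,\mathfrak X})=\lim_{X\to\infty}\mathcal W\big(R(h_X)\Theta'_{s,\mathfrak X}\big).\tag{6.2}$$

## 7. The linear side

Let $H\subset G'=\mathrm{GL}_{2n}$ be the Shalika subgroup, with its character $\psi_H$. Index the standard basis by $1,\dots,n,1',\dots,n'$, and call $i$ and $i'$ *partners*. The Lie algebra $\mathfrak h$ is spanned by the matrices $e_{ij'}$ and $e_{ij}+e_{i'j'}$. The character $\psi_H$ is given by the sum of the coordinates along the $e_{ii'}$.

Apply the Bruhat decomposition first to $G'$ and then to $\mathrm{GL}_n$. It shows that the double cosets of $H$ and a Borel subgroup containing the diagonal torus are represented by permutation matrices.

### 7.1 The spectral terms

Let $\pi=\boxplus_k\tau_k\in\mathfrak P$. A function $\beta$ from the indices to $\{1,\dots,r\}$, with $|\beta^{-1}(k)|=\deg\tau_k$, defines a parabolic subgroup $Q_\beta$. Its Lie algebra contains $e_{xy}$ exactly when $\beta(x)\le\beta(y)$.

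Fix $Q=Q_\beta=LU_Q$ with $\beta(i)=\beta(i')$ for all $i$. Let $I(\pi)$ be the irreducible representation unitarily induced from $\tau=\otimes\tau_k$. Let $A_L$ be the connected split central subgroup of $L$ at infinity, modulo that of $G'$.

Consider smooth functions $\Phi$ on $U_Q(\mathbb A)L(F)\backslash G'(\mathbb A)$ of type $\tau$ that are compactly supported in the $A_L$-direction. Let $E_\Phi$ be the associated pseudo-Eisenstein series, and put
$$\Phi^0(g)=\int_{A_L}\delta_Q(a)^{-1/2}\Phi(ag)\,da\ \in I(\pi).$$
When $r=1$ we simply have $E_\Phi=\Phi=\Phi^0$.

**Lemma 7.1.** *There is a nonzero continuous $(H(\mathbb A),\psi_H)$-equivariant functional $\Lambda_\pi$ on $I(\pi)$ such that $\mathrm{Sh}_1(E_\Phi)=\Lambda_\pi(\Phi^0)$.*

*Proof.* The series $\sum_\gamma|\Phi(\gamma g)|$ is bounded [MW, II.1.10], and $[H]$ has finite volume. So we may unfold. Each double coset contributes an integral over $(H\cap Q_\beta)(F)\backslash H(\mathbb A)$, modulo the centre, for some $\beta$.

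If $\beta(i)<\beta(i')$ for some $i$, the term vanishes by integration along $e_{ii'}$. So assume $\beta(i')\le\beta(i)$ for all $i$.

Suppose $x,y$ lie in one block, and the partner of $x$ lies in an earlier block than the partner of $y$. By our assumption, $(x,y)$ is not of the form $(i',j)$. In each of the other three cases, $e_{xy}$ is the Levi component of one of the listed generators of $\mathfrak h$, and $\psi_H$ is trivial along that generator. These $e_{xy}$ span the nilradical of a parabolic subalgebra of the block. By cuspidality, the term vanishes unless the partners of each block lie in a single block.

If two different blocks $k,l$ are paired in this way, then one is primed and the other is unprimed. The term then contains the Petersson pairing of $\tau_k$ with $\tau_l$. This vanishes, because the two representations are distinct and self-dual.

Only the coset of $Q$ remains. The group $H\cap L$ is the product of the Shalika subgroups of the blocks, and $\delta_{H\cap Q}=\delta_Q^{1/2}$ on it. So the remaining term is $\Lambda_\pi(\Phi^0)$, where
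$$\Lambda_\pi(\varphi)=\int_{(H\cap Q)(\mathbb A)\backslash H(\mathbb A)}\mathrm{Sh}_L\big(\varphi(\,\cdot\,x)\big)\,\psi_H(x)^{-1}dx$$
and $\mathrm{Sh}_L$ is the product of the Shalika periods of the blocks. The unfolding shows that this integral converges absolutely and is continuous in $\varphi$.

By Jacquet–Shalika [JS], $\mathrm{Sh}_L$ is nonzero on $\tau$. For suitable $\varphi$, the integrand is therefore a nonzero finite measure. Its domain injects into the compact space $Q(\mathbb A)\backslash G'(\mathbb A)$. Multiplying $\varphi$ by a suitable smooth function on that space makes the integral nonzero. ∎

Let $\mathrm{Eis}(\varphi)$ be the Eisenstein series of $\varphi\in I(\pi)$ at the origin, where it is holomorphic. Its Whittaker coefficient is a Jacquet integral divided by $\prod_{k<l}L^S(1,\tau_k\times\widetilde\tau_l)$ [Sh2]. These $L$-values are finite, so $\mathcal W\circ\mathrm{Eis}\ne0$.

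From now on take $S$ so large that the following hold.

- For each $\pi\in\mathfrak P$, both $\Lambda_\pi$ and $\mathcal W\circ\mathrm{Eis}$ are nonzero on $I(\pi)^{K^S}\cong\pi_S$.
- The $\pi_S$, for $\pi\in\mathfrak P$, are pairwise non-isomorphic.

Define a smooth vector $v_\pi(\phi'_S)\in I(\pi)^{K^S}$ by
$$\langle v_\pi(\phi'_S),\varphi\rangle=\int_{H(F_S)\backslash G'(F_S)}\phi'_S(1,g)\,\overline{\Lambda_\pi(g\varphi)}\,dg\qquad(\varphi\in I(\pi)^{K^S}).$$
Put $\mathcal B_\pi(\phi'_S)=\mathcal W(\mathrm{Eis}(v_\pi(\phi'_S)))$.

The map $\phi_S'\mapsto\phi'_S(1,\cdot)$ identifies test functions with $C_c^\infty(H(F_S)\backslash G'(F_S),\psi_H)$. So we may view $\mathcal B_\pi$ as a distribution on $G'(F_S)$. It is a nonzero generalized matrix coefficient of the irreducible representation $\pi_S$. In particular, the $\mathcal B_\pi$ are linearly independent.

**Proposition 7.2.** *For matching test functions and all $s\in\mathbb C$,*
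$$\mathcal W(\Theta_{s,\mathfrak X})=\sum_{\pi\in\mathfrak P}L^S(s+\tfrac12,\pi)\,\mathcal B_\pi(\phi'_S).\tag{7.1}$$

*Proof.* Let $v\notin S$, and let $\xi$ be a spherical Shalika function of $\pi_v$. For $\mathrm{Re}\,s\gg0$ we have the identity of Friedberg–Jacquet [FJ1]:
$$\int_{\mathrm{GL}_n(F_v)\cap M_n(\mathcal O_v)}\xi\begin{pmatrix}a&\\&1\end{pmatrix}|\det a|^s\,da=L(s+\tfrac12,\pi_v)\,\xi(1).$$
Indeed, the right side is the Godement–Jacquet integral of $\xi(g)|\det g|^{s+n}$ over integral $g$. Write $g\in\left(\begin{smallmatrix}a&x\\0&d\end{smallmatrix}\right)K'_v$. The integral over $x$ vanishes unless $d\in\mathrm{GL}_n(\mathcal O_v)$, and what remains is the left side.

The group $M'(F)$ acts transitively on the invertible matrices $B$. Unfold (5.1), and use Lemma 7.1, the identity above, and $\bar\pi\cong\pi$. For $K^S$-invariant $\Phi$ this gives
$$\langle\Theta'_s,E_\Phi\rangle=\int_{H(\mathbb A)\backslash G'(\mathbb A)}\phi'_s(1,g)\,\overline{\Lambda_\pi(g\Phi^0)}\,dg=L^S(s+\tfrac12,\pi)\,\langle v_\pi(\phi'_S),\Phi^0\rangle .$$
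The two outer terms are entire, so they agree for all $s$.

Let $\chi$ be the cuspidal datum of $\pi$. We have shown that the $\tau$-part of the constant term of $\Theta'_{s,\chi}$ along $Q$ is $L^S(s+\frac12,\pi)\,v_\pi(\phi'_S)$. The same calculation applies to every ordering of the $\tau_k$. So every cuspidal component of $\Theta'_{s,\chi}$ lies in a unitarily induced representation isomorphic to $\pi$.

A function of uniform moderate growth is determined by its cuspidal components [MW, I.3.7]. Hence $\Theta'_{s,\chi}$ is an eigenfunction of $\mathfrak z$. It is thus an automorphic form with cuspidal support $(L,\tau)$.

By Franke's theorem [Fr], applied to each $K_\infty$-isotypic component, such a form is a sum of derivatives at the origin of Eisenstein series induced from $(Q,\tau)$. Because the $\tau_k$ are distinct, only the trivial Weyl element contributes to the $\tau$-part of their constant terms along $Q$. That part therefore determines the form. We conclude that
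$$\Theta'_{s,\chi}=L^S(s+\tfrac12,\pi)\,\mathrm{Eis}(v_\pi(\phi'_S)).$$
The operator $R(h_X)$ acts on this by $\widehat h_X(\Pi)$, which tends to $1$. Now apply (6.2). ∎

### 7.2 Regular test functions suffice

**Lemma 7.3.** *A nonzero linear combination $\mathcal B$ of the $\mathcal B_\pi$ is nonzero on some $\otimes\phi'_v$ that is regular at every non-complex $v\in S$.*

*Proof.* Choose a pure tensor on which $\mathcal B$ is nonzero. We replace its factors one at a time. Fixing the factors away from $v$ gives a nonzero distribution $\xi$ on $G'(F_v)$. It is equivariant under $H$ on the left, and under a generic character of $N'$ on the right. Let $B'$ be the Borel subgroup containing $N'$. Regular test functions are those supported in the open double coset $HwB'$. So we must show that $\xi$ is nonzero there.

Suppose $v$ is real. All the $\pi_v$ have the same infinitesimal character, so $\xi$ is a $\mathfrak z$-eigendistribution. By [AG, Theorem A], no nonzero eigendistribution with these equivariance properties is supported outside the open double coset.

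Suppose $v$ is finite. Then $\xi$ is finite under the Bernstein centre, so its wave front set is nilpotent [AGS, Theorem A]. Let $Z$ be the union of the double cosets that contain a point $y$ at which the two characters are incompatible on $H\cap yN'y^{-1}$. By [AGK, Theorem A], a nonzero equivariant distribution with nilpotent wave front set is not supported on $Z$. It remains to show that a double coset outside $Z$ is open.

Represent the coset by a permutation, that is, by a total order on the indices. Let $\mathfrak n$ be the corresponding maximal nilpotent subalgebra. Translating $y$ by the diagonal torus produces every generic character. So compatibility at all points forces every simple root coordinate to vanish on $\mathfrak h\cap\mathfrak n$.

Applied to $e_{ij'}$, this says that no unprimed index is immediately followed by a primed one. So all primed indices come first. Applied to $e_{ij}+e_{i'j'}$, it says that the primed and unprimed indices are in opposite orders. This is the coset $HwB'$. ∎

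## 8. Proofs of the theorems

### Proof of Theorem B

Let $s$ be a real number such that $L^S(s+\frac12,\pi)\ne0$ for some $\pi\in\mathfrak P$. The right side of (7.1) is then a nonzero distribution. By Lemma 7.3, there are matching test functions with $\mathcal W(\Theta_{s,\mathfrak X})\ne0$.

The function $\Theta_{s,\mathfrak X}$ is a smooth vector in the cuspidal spectrum. Its expansion along irreducible subrepresentations converges locally uniformly. So some irreducible component has a nonzero Whittaker coefficient. We obtain a generic cuspidal $\sigma$ with base change $\Pi$, and $\varphi\in\sigma$ with $\langle\Theta_s,\varphi\rangle\ne0$.

For part 1, take $s$ large. Unfolding the second expression in (5.1) gives
$$\langle\Theta_s,\varphi\rangle=\sum_B\int_{H_B(\mathbb A)\backslash G(\mathbb A)}\phi_s(B,g)\,\overline{\mathrm{Sh}_B(g\varphi)}\,dg .$$
Here $B$ runs over the equivalence classes in $\mathrm{Her}_n^\circ(F)$, and $H_B=m(\mathrm U(B))\,n(\mathrm{Her}_n)$. So some $\mathrm{Sh}_B$ is nonzero on $\sigma$.

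For part 2, take $s=0$. The local $L$-factors of unitary generic representations are finite and nonzero at $\frac12$. So the hypothesis gives $L^S(\frac12,\pi)\ne0$ for some $\pi\in\mathfrak P$. Unfolding the first expression in (5.1) gives
$$\langle\Theta_0,\varphi\rangle=\int_{M(\mathbb A)\backslash G(\mathbb A)}f_s(g)\big|_{s=0}\int_{[M]}\overline{\varphi(mg)}\,dm\,dg .$$
So the $M$-period is nonzero on $\sigma$. ∎

### Proof of Theorem A

Take $\sigma$ and $B$ as in Theorem B(1). Consider theta lifts between $G$ and the groups $\mathrm U(V)$ with $\dim V$ even, using trivial splitting characters. We need two known facts.

- If $L^S(\frac12,\sigma)\ne0$, then $\sigma$ has a nonzero theta lift to some $\mathrm U(V)$ with $\dim V\le2n$. This is a consequence of the regularized Siegel–Weil formula; see [Y], [JW] and [W2].
- A nonzero lift with $\dim V$ minimal is an irreducible cuspidal representation $\varrho$, and the theta lift of $\varrho$ back to $G$ is $\sigma$ [W1, W2].

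Since $L^S(\frac12,\sigma)=L^S(\frac12,\Pi)\ne0$, we obtain such $V$ and $\varrho$.

Suppose $\dim V<2n$. By the unramified theta correspondence, $q_v^{1/2}$ would be a Satake eigenvalue of $\sigma_v$ at almost all split $v$. This is impossible for a unitary generic representation of $\mathrm{GL}_{2n}(F_v)$. So $\dim V=2n$. The unramified correspondence then shows that $\varrho$ has weak base change $\Pi$.

Realize the Weil representation on the Schwartz space of $V^n(\mathbb A)$. For a Schwartz function $\xi$ and $\varphi\in\varrho$, the lift $\vartheta(\xi,\varphi)\in\sigma$ satisfies
$$\mathrm{Sh}_B(\vartheta(\xi,\varphi))=\int_{[\mathrm U(B)]}\int_{[\mathrm U(V)]}\ \sum_{x\in V^n,\ (x,x)=B}\xi(h^{-1}xa)\,\overline{\varphi(h)}\,dh\,da .$$
This is nonzero for some $\xi$ and $\varphi$. In particular, some $x_0\in V^n$ has Gram matrix $B$. Let $W_1$ be the span of $x_0$, and let $W_2=W_1^\perp$. Both have dimension $n$.

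By Witt's theorem the sum runs over a single $\mathrm U(V)(F)$-orbit, with stabilizer $\mathrm U(W_2)$. Also $x_0$ identifies $\mathrm U(B)$ with $\mathrm U(W_1)$. So the expression equals
$$\int_{\mathrm U(W_2)(\mathbb A)\backslash\mathrm U(V)(\mathbb A)}\xi(h^{-1}x_0)\int_{[\mathrm U(W_1)\times\mathrm U(W_2)]}\overline{\varphi(h'h)}\,dh'\,dh .$$
The unfolding converges absolutely, because $\varphi$ is bounded, the inner domain has finite volume, and the orbit of $x_0$ is closed. Hence the $\mathrm U(W_1)\times\mathrm U(W_2)$-period is nonzero on $\varrho$. ∎
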